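\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\K}{\operatorname{K}}
\newcommand{\KK}{\operatorname{KK}}
\newcommand{\KR}{\operatorname{KR}}
\newcommand{\KKR}{\operatorname{KKR}}
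\newcommand{\KCRT}{\operatorname{K}^{CRT}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cstar}{\mathrm{C}^*}

\title[Classification by equivariant $\KKR$-theory]{Equivariant $\KKR$-equivalence and classification of ``real'' $\cstar$-algebras and finite group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that real $\cstar$-algebras whose complexifications are unital, separable, simple, nuclear, $\cZ$-stable and satisfy the UCT are classified by united $\K$-theory and traces. This follows from a theorem lifting equivariant $\KK$-equivalences to conjugacies, for complex and ``real'' actions of finite groups with the tracial Rokhlin property. Consequences for generalised actions and for twisted groupoid algebras are given.
\end{abstract}

\maketitle
\tableofcontents

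\section{Introduction}

Kasparov built his bivariant theory~\cite{Kas} for complex, real and ``real'' $\cstar$-algebras at the same time. A \emph{``real''} $\cstar$-algebra is a complex one with a conjugate-linear automorphism $a\mapsto\bar a$ of order two; taking fixed points identifies these objects with $\cstar$-algebras over $\RR$. The equivariant theory was carried over to groupoids by Le Gall~\cite{LG}. Moutuou~\cite{Mou} extended it to ``real'' groupoids acting by Morita equivalences (\emph{generalised actions}), and obtained Bott periodicity and the Thom isomorphism in twisted $\KR$-theory from invertible $\KKR$-classes. One would like to know how much of an algebra, of its involution and of its symmetries such an invertible class remembers.

Call a complex $\cstar$-algebra \emph{classifiable} if it is unital, separable, simple, nuclear, absorbs the Jiang--Su algebra $\cZ$ and satisfies the UCT. Such algebras are determined by $\K$-theory and traces~\cite{GLN,EGLN,TWW,CETWW,CGSTW}. When there is no trace, the ``real'' version of this theorem is due to Boersema, Ruiz and Stacey~\cite{BRS}, and the equivariant version to Gabe and Szab\'o~\cite{GS}.

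In this article we treat algebras that have traces. We show (Theorem~\ref{thm:real}) that two classifiable algebras with ``real'' structures are isomorphic as ``real'' algebras if and only if
\[
\bigl(\KCRT(A),[1_A],T(A)\bigr)\cong\bigl(\KCRT(B),[1_B],T(B)\bigr).
\]
Here $\KCRT$ is united $\K$-theory, the trace simplex carries its involution, and the isomorphism must respect the pairing of traces with $\K_0$. Nothing is assumed about the involutions or the trace simplices. This is the case of the trivial group in a more general result (Theorem~\ref{thm:conj}). Let a finite group $G$, complex or ``real'', act with the tracial Rokhlin property on classifiable algebras $A$ and $B$ having traces. Then the actions are conjugate if and only if there are an invertible class and a compatible equivariant affine homeomorphism
\[
\kappa\in\KK_G(A,B)\ \ \text{or}\ \ \KKR_G(A,B),\quad \kappa_*[1_A]=[1_B],\qquad \gamma:T(B)\longrightarrow T(A).
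\]
Without the condition on units one classifies up to equivariant Morita equivalence, which covers generalised actions. We do not treat non-unital algebras or infinite groups.

Conventions and quoted results are collected in section~\ref{sec:prelim}. In section~\ref{sec:towers} we show that conjugate-linear symmetries always have Rokhlin towers in the tracial sequence algebra. These towers exist only modulo the trace-kernel ideal, but we prove in section~\ref{sec:abs} that they suffice to make the Elliott--Kucerovsky absorption theorem equivariant. Lifts across the trace-kernel extension are classified in section~\ref{sec:lifts}. In section~\ref{sec:exist} we replace a homomorphism whose $\KK$-class and trace map are equivariant by an equivariant homomorphism. Conjugacy is established in section~\ref{sec:conj}, and section~\ref{sec:real} is devoted to ``real'' algebras and groupoids.

The strategy of lifting across the trace-kernel extension is that of Schafhauser~\cite{Sch1} and of Carri\'on, Gabe, Schafhauser, Tikuisis and White~\cite{CGSTW}. The use of a one-sided inverse in section~\ref{sec:conj} is modelled on~\cite{Sch2}. Averaging over towers goes back to Izumi~\cite{Izu}, and Lemmas~\ref{lem:stable} and~\ref{lem:repar} adapt arguments of Dadarlat--Eilers~\cite{DE} and Gabe~\cite{Gabe}. For uniqueness theorems for Cuntz pairs without stabilisation, compare~\cite{CGSTW,Sza2}.

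To our knowledge, ``real'' algebras with traces had been classified only when the involution respects a given inductive limit decomposition, as for real AF algebras~\cite{GH,Sta,Gio}. The von Neumann prototype is the uniqueness of the real hyperfinite factor~\cite{Sto}. For finite groups, general results were available under the Rokhlin property~\cite{Izu}, which is much stronger than its tracial version and is impossible on $\cZ$.

\section{Preliminaries and conventions}\label{sec:prelim}

2.1. Let $G$ be a finite group. In the \emph{complex case} we put $\Ga=G$. In the \emph{``real'' case} $G$ carries an involution and $\Ga=G\rtimes\ZZ_2$. A \emph{$\Ga$-algebra} is a trivially graded complex $\cstar$-algebra on which $\Ga$ acts by $^*$-automorphisms, linear for $g\in G$ and conjugate-linear for $g\notin G$. Hilbert $\Ga$-modules are defined in the same way. An element or operator is \emph{invariant} if it is fixed by $\Ga$.

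The group acts on $\CC$, $M_n$ and the universal UHF algebra $\cQ$ through $\Ga/G$ by entrywise conjugation. It acts on $C(\Ga)$ by $g(\delta_h)=\delta_{gh}$, and on tensor products diagonally. We write $\tr$ for the invariant tracial state of any of these algebras. On tracial states, $(g\tau)(b)=\tau(g^{-1}b)$ for $b=b^*$. A unital homomorphism $\vp$ induces $T(\vp):\tau\mapsto\tau\circ\vp$. We write $\vp\sim\psi$ if $\psi=\Ad u\circ\vp$ for an invariant unitary $u$, and $\vp\approx\psi$ if $\psi$ is a pointwise limit of such conjugates.

\medskip
2.2. We write $\KK^\Ga$ for Kasparov's $\KK_G$ in the complex case and $\KKR_G$ in the ``real'' case. The symbol $\KK$ denotes the complex non-equivariant theory. If the second variable is not separable, we take the inductive limit over its separable $\Ga$-subalgebras. Modules are countably generated. The following facts are standard~\cite[\S\S4--7]{Kas}, \cite{Ska,BS}.

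(K1) For $A$ unital, classes in $\KK^\Ga(A,I)$ are given by triples $(\pi_0,\pi_1,F)$. Here the $\pi_i$ are unital equivariant representations on Hilbert $\Ga$-modules over $I$, and $F$ is an invariant operator which, modulo compacts, is unitary and intertwines them. The triple is \emph{degenerate} if this holds exactly. Its class is zero if and only if, after adding a degenerate triple, it becomes degenerate by a norm-continuous deformation of $F$.

A \emph{Cuntz pair} consists of two equivariant representations on one module, not necessarily unital, which agree modulo compacts. It has a class $[\pi_0,\pi_1]$, and every class is of this form. If $I$ is an ideal of $E$ and $\vp,\psi:A\to E$ agree modulo $I$, then $[\vp,\psi]\in\KK^\Ga(A,I)$ maps to $[\vp]-[\psi]$.

(K2) Extensions with separable nuclear quotient are equivariantly semisplit, and so give long exact sequences for $\KK^\Ga(A,-)$. All extensions give long exact sequences for $\K^\Ga_*=\KK^\Ga_*(\CC,-)$. For unital $N$, the group $\K_1^\Ga(N)$ is generated by the invariant unitaries of the algebras $N\otimes\cL(V)$, where $V$ is a finite-dimensional Hilbert $\Ga$-space.

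(K3) Let $0\to I\to E\to A\to0$ be an extension of separable $\Ga$-algebras with $A$ nuclear, and write $e\mapsto\dot e$ for the quotient map. If $1_A$ lifts to $\KK^\Ga(A,E)$, then the class of the extension in $\operatorname{Ext}=\KK^\Ga_1$ vanishes. This means that there are equivariant representations $\sigma$ of $A$ on a module $\cE$, and $\rho$ on $I\oplus\cE$, such that
\begin{equation}\label{eq:genlift}
\rho(\dot e)-\bigl(e\oplus\sigma(\dot e)\bigr)\in\cK(I\oplus\cE)\qquad(e\in E).
\end{equation}

\medskip
2.3. Let $B$ be unital and simple with $T(B)\neq\emptyset$, and put $\|b\|_2=\sup_{\tau\in T(B)}\tau(b^*b)^{1/2}$. Let $B_\infty=\ell^\infty(B)/c_0(B)$, and let $\iota:B\to B_\infty$ be the inclusion. The sequences with $\|b_n\|_2\to0$ form an ideal $J$, giving the \emph{trace-kernel extension}
\[
0\longrightarrow J\longrightarrow B_\infty\overset{q}{\longrightarrow}B^\infty\longrightarrow0 .
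\]
We regard $B$ as a subalgebra of $B^\infty$. Every trace of $B$ extends to $B^\infty$.

By a \emph{diagonal argument} we mean Kirchberg's $\ve$-test~\cite[Lemma A.1]{Kir}: countably many relations on bounded elements of $B_\infty$, measured in norm or in $\limsup\|\cdot\|_2$, can be satisfied exactly if any finitely many can be satisfied with arbitrarily small error. Invariant unitaries of $B_\infty$ are represented by sequences of invariant unitaries. Hence $\vp\approx\psi$ if and only if $\iota\vp\sim\iota\psi$, when the domain is separable. For the same reason $\iota$ is injective on $\K^\Ga_*$.

For a subgroup $H\subset\Ga$, an \emph{$H$-tower} is a family of projections $(p_h)_{h\in H}$ with sum $1$ and $g(p_h)=p_{gh}$ for $g,h\in H$.

\begin{df}
A $\Ga$-algebra $B$ is \emph{admissible} if it is unital, separable, simple, nuclear and $\cZ$-stable, $T(B)\ne\emptyset$, and $B^\infty\cap B'$ contains a $G$-tower.
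\end{df}

The last condition is what we call the \emph{tracial Rokhlin property}; it is the sequence algebra form of the weak version of Phillips' notion~\cite{Phi,MS}. If $B$ has a unique trace $\tau$, it says that every $g\in G\setminus\{1\}$ is outer on $\pi_\tau(B)''$. It concerns only the linear automorphisms, and it is empty if $G$ is trivial. By reindexing, a $G$-tower can be chosen to commute with any separable subset of $B^\infty$. By $\cZ$-stability, so can a (non-equivariant) unital copy of $\cQ$.

\medskip
2.4. We use the following non-equivariant results, in which $B$ is admissible.

(C1) Let $D$ be separable and nuclear. Two unital homomorphisms $D\to B^\infty$ inducing the same map on traces are unitarily equivalent~\cite[Theorem A]{CETW}.

(C2) $B$ has stable rank one and strict comparison by traces. In particular, an element of $\K_0(B)$ which is strictly positive on all traces is positive~\cite{Ror}.

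(C3) Let $0\to I\to E\to A\to0$ be a unital separable extension with $I$ stable and $A$ nuclear. Suppose it is \emph{purely large}: for every $c\in E\setminus I$, the algebra $\overline{cIc^*}$ contains a stable subalgebra that is full in $I$. Then its sum with any unitally split extension is unitarily equivalent to it~\cite[Theorem 6]{EK}.

(C4) For classifiable algebras with traces, every isomorphism of the invariant $(\K_0,[1],\K_1,T)$ that respects the pairing is induced by an isomorphism of the algebras~\cite{GLN,EGLN,TWW,CETWW}; see also~\cite{CGSTW}.

\section{Rokhlin towers in the tracial sequence algebra}\label{sec:towers}

In this section $B$ is admissible, $\tau$ ranges over $T(B^\infty)$, and $S$ denotes a separable unital $\Ga$-subalgebra of $B^\infty$. If a unital copy of $M_n$ commutes with $z$, then $x\mapsto\tau(xz)$ is tracial on it, and so
\begin{equation}\label{eq:indep}
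\tau(xz)=\tr(x)\tau(z)\qquad(x\in M_n).
\end{equation}

Let $D$ be an $H$-algebra and $f:D\to B^\infty\cap S'$ a unital homomorphism. Let $(p_h)$ be an $H$-tower commuting with $S$ and with all translates of $f(D)$. Then
\begin{equation}\label{eq:average}
x\longmapsto\sum_{h\in H}p_h\,h\bigl(f(h^{-1}x)\bigr)
\end{equation}
is an $H$-equivariant unital homomorphism into $B^\infty\cap S'$. Taking $H=G$, we see that $N=(B^\infty)^G$ contains unital copies of $M_n$ commuting with $S$. In the ``real'' case, $\Ga/G$ acts on $N$ by a conjugate-linear involution $x\mapsto\bar x$.

\begin{lem}\label{lem:increment}
In the ``real'' case there is a contraction $d\in N\cap S'$ with $d=d^*=-\bar d$ such that, for all $\tau$ and all $z\in S_+$,
\[
\tau(dz)=0,\qquad\tau(d^2z)\ge c\,\tau(z),\qquad\text{where } c=1/243.
\]
\end{lem}

\begin{proof}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices of a unital copy of $M_2$ in $N\cap S'$, and put $y_a=\sigma_a-\bar\sigma_a$. We have $\sigma_1\sigma_2=i\sigma_3$ and $\bar\sigma_1\bar\sigma_2=-i\bar\sigma_3$. Therefore
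\[
2i\sigma_3=y_1\sigma_2+\bar\sigma_1y_2+iy_3 .
\]
The functional $x\mapsto\tau(xz)$ is a positive trace on $B^\infty\cap S'$. The triangle inequality for its $2$-seminorm gives $2\tau(z)^{1/2}\le\sum_a\tau(y_a^2z)^{1/2}$, whence
\begin{equation}\label{eq:pauli}
\sum_a\tau(y_a^2z)\ge\tfrac43\tau(z).
\end{equation}

We choose $m_1,m_2,m_3$ successively. Let $S_a$ be the $\Ga$-algebra generated by $S$, the three Pauli matrices and the $m_b$ with $b<a$. Let $p$ be a minimal projection of a unital copy of $M_4$ in $N\cap S_a'$, and put $m_a=p+\bar p-\frac12$. Then $m_a=m_a^*=\bar m_a$ and $\|m_a\|\le\frac32$. By~\eqref{eq:indep}, applied to $M_4$ and to its conjugate, $\tau(m_aw)=0$ for $w\in S_a$. Moreover $m_a^2=\frac14+p\bar p+\bar pp$. For positive $w\in S_a$ we have $\tau(p\bar pw)=\tau(p\bar ppw)\geq 0$, and so $\tau(m_a^2w)\ge\frac14\tau(w)$.

Put $d=\frac19\sum_am_ay_a$. It is a self-adjoint contraction with $\bar d=-d$ and $\tau(dz)=0$. The terms with $a\ne b$ in $\tau(d^2z)$ vanish, by the property of $m_{\max(a,b)}$. Hence $\tau(d^2z)\ge\frac1{324}\sum_a\tau(y_a^2z)$, and~\eqref{eq:pauli} finishes the proof.
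\end{proof}

\begin{lem}\label{lem:antilinear}
In the ``real'' case there is a projection $p\in N\cap S'$ with $\bar p=1-p$.
\end{lem}

\begin{proof}
Define $x_0=0$ and $x_{k+1}=x_k+(1-|x_k|)d_k$, where $d_k$ is given by Lemma~\ref{lem:increment} for the algebra generated by $S$ and $x_k$. By induction, $x_k$ is a self-adjoint contraction in $N\cap S'$ with $\bar x_k=-x_k$. Put $\ve_k=\tau(1-x_k^2)$. Since $1-|x_k|\ge\frac12(1-x_k^2)$, we get
\[
\ve_{k+1}\le\ve_k-c\,\tau\bigl((1-|x_k|)^2\bigr)\le\ve_k-\tfrac c4\ve_k^2 .
\]
Thus $\ve_k\le4/(ck)$, uniformly in $\tau$. A diagonal argument gives $x\in N\cap S'$ with $x=x^*=-\bar x$ and $x^2=1$. Take $p=\frac12(1+x)$.
\end{proof}

\begin{pro}\label{pro:tower}
There is a unital equivariant homomorphism $j_0:\cQ\otimes C(\Ga)\to B^\infty\cap S'$ such that $\tau(j_0(x)z)=\tr(x)\tau(z)$ for all $\tau$, all $x$ and all $z\in S$.
\end{pro}

\begin{proof}
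We first need $\Ga$-towers commuting with $S$. In the complex case they are given. In the ``real'' case, take $p$ from Lemma~\ref{lem:antilinear} and a $G$-tower $(p_h)$ commuting with $S$ and $p$. The $G$-translates of $pp_1$ add up to $p$, and its remaining translates add up to $1-p$. So the translates of $pp_1$ form a $\Ga$-tower.

Now~\eqref{eq:average} with $H=\Ga$ gives equivariant unital copies of $\cQ$ commuting with any separable set. Let $(p_g)$ be a $\Ga$-tower commuting with $S$. Let $(r_h)_{h\in\Ga}$ be the diagonal projections of an equivariant copy of $M_{|\Ga|}$ commuting with $S$ and with the tower. Then $p'_g=\sum_hr_hp_{gh}$ is a $\Ga$-tower, and $\tau(p'_gz)=\tau(z)/|\Ga|$ by~\eqref{eq:indep}. Combine it with an equivariant copy of $\cQ$ commuting with $S$ and $(p'_g)$.
\end{proof}

\begin{pro}\label{pro:tracial}
Let $D$ be a separable unital nuclear $\Ga$-algebra, and let $\theta,\theta':D\to B^\infty$ be unital and equivariant.
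\begin{enumerate}
\item If $T(\theta)=T(\theta')$, then $\theta\sim\theta'$.
\item The group of invariant unitaries of $B^\infty\cap\theta(D)'$ is path connected.
\end{enumerate}
In particular, invariant unitaries of $B^\infty$ lift to invariant unitaries of $B_\infty$, and $\K_1^\Ga(B^\infty)=0$.
\end{pro}

\begin{proof}
(1) By (C1), $\theta'=\Ad u\circ\theta$ for some unitary $u$. Choose a $\Ga$-tower commuting with $\theta(D)$, $\theta'(D)$ and the translates of $u$. Then $\sum_gp_g\,g(u)$ is an invariant unitary with the same property as $u$.

(2) Let $u$ be an invariant unitary commuting with $\theta(D)$. In a unital copy of $\cQ$ commuting with $u$ and $\theta(D)$, choose a skew-adjoint $k$ such that $v=e^k$ satisfies $\tr(v^n)=0$ for $n\ne0$. By~\eqref{eq:indep}, the homomorphisms $D\otimes C(\mathbb T)\to B^\infty$ defined by $(\theta,uv)$ and by $(\theta,v)$ agree on traces. By (C1), $uv=wvw^*$ for a unitary $w$ commuting with $\theta(D)$. Hence $u=e^ae^b$, where $a=wkw^*$ and $b=-k$ are skew-adjoint and commute with $\theta(D)$.

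Choose a tower commuting with $\theta(D)$ and the translates of $a$ and $b$. Then $a'=\sum p_g\,g(a)$ and $b'=\sum p_g\,g(b)$ are invariant and skew-adjoint, commute with $\theta(D)$, and satisfy $e^{a'}e^{b'}=\sum p_g\,g(u)=u$.

For the last assertions take $D=\CC$, and note that $B\otimes\cL(V)$ is again admissible.
\end{proof}

\section{Equivariant absorption}\label{sec:abs}

Let $B$ be admissible and let $A$ be a separable unital nuclear $\Ga$-algebra. We call a unital homomorphism $\theta:A\to B^\infty$ \emph{full} if $\inf_\tau\tau(\theta(a))>0$ for every non-zero $a\in A_+$. This is automatic when $A$ is simple. For $\theta$ full and equivariant, put $E_\theta=q^{-1}(\theta(A))$. It is an extension of $A$ by $J$, whose quotient map we write $e\mapsto\dot e$.

\begin{lem}\label{lem:large}
Every separable subset of $E_\theta$ lies in a separable unital $\Ga$-subalgebra $E\subset E_\theta$, mapping onto $A$, such that $I=E\cap J$ is stable and the extension $0\to I\to E\to A\to0$ is purely large.
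\end{lem}

\begin{proof}
Consider the following property of an ideal $I$ of $E$:
\begin{itemize}
\item[$(*)$] for $x\in E_+\setminus I$, $b\in I_+$ and $\ve>0$, there is $y\in I$ with $\|y^*xy-b\|<\ve$.
\end{itemize}
We check it for $J\subset E_\theta$. Represent $x$ and $b$ by positive sequences. By fullness there is $t>0$ with $\tau(x_n)\ge2t$ for all $\tau\in T(B)$ and all large $n$. On the other hand $\sup_\tau\tau(b_n)\to0$. By (C2), $(b_n-\ve)_+$ is Cuntz subequivalent to $(x_n-t)_+$ for large $n$. So there are $z_n$ with $z_n^*z_n=(b_n-2\ve)_+$ and with $z_nz_n^*$ in the hereditary subalgebra of $(x_n-t)_+$. Then $z=(z_n)\in J$. Put $y=f(x)z$, where $f(s)=\max(s,t)^{-1/2}$. Then $y^*xy=(b-2\ve)_+$, which proves $(*)$.

Start with a separable unital $\Ga$-subalgebra that contains the given set and maps onto $A$. Adjoin elements $y$ for countably many data: $\ve$ rational, $b$ in a dense set of positive elements of the ideal, and $x=(x'-\delta)_+\notin J$ with $x'$ in a dense set of positive elements and $\delta$ rational. Repeat this countably often, and let $E$ be the closed union. It has property $(*)$, because $\|x-x'\|<\delta$ implies $(x'-\delta)_+=w^*xw$ for some $w\in E$.

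Now let $x\in E_+\setminus I$ and $H=\overline{xIx}$. By $(*)$, $H$ is full in $I$. Let $a,e\in H_+$ satisfy $ea=a$. The element $x'=(1-e)x(1-e)$ lies in $\overline{xEx}\setminus I$ and is orthogonal to $a$. Choose $y$ with $y^*x'y$ close to $e$. Then $z=x'^{1/2}ya^{1/2}$ lies in $H$, the element $z^*z$ is close to $a$, and $azz^*=0$. By the criterion of Hjelmborg and R\o rdam~\cite[Theorem 2.1, Proposition 2.2]{HR}, $H$ is stable. The case $x=1$ shows that $I$ is stable.
\end{proof}

\begin{df}
Let $E\subset E_\theta$ be a separable unital $\Ga$-subalgebra mapping onto $A$, in which $I=E\cap J$ is essential. We call $E$ \emph{absorbing} if the following holds. For every unital equivariant representation $\sigma$ of $A$ on a Hilbert $\Ga$-module $\cE$ over $I$, there is a norm-continuous path of invariant unitaries $U_t:I\oplus\cE\to I$, $t\ge0$, such that for every $e\in E$
\begin{equation}\label{eq:absorb}
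U_t\bigl(e\oplus\sigma(\dot e)\bigr)U_t^*-e\ \text{ lies in $I$ and tends to $0$ as $t\to\infty$.}
\end{equation}
\end{df}

\begin{pro}\label{pro:absorb}
Every separable subset of $E_\theta$ lies in an absorbing subalgebra.
\end{pro}

\begin{proof}
By Proposition~\ref{pro:tower}, $\theta$ extends to a full equivariant homomorphism $\theta':A\otimes C(\Ga)\to B^\infty$. Apply Lemma~\ref{lem:large} to $\theta'$ to get $E'$ and $I=E'\cap J$, which we may take non-zero. Put $E=E'\cap E_\theta$. By $(*)$, $I$ is essential in $E$.

Let $\sigma$ be given, and let $\sigma^\infty$ be its amplification to $\cE^\infty=\cE\otimes\ell^2$. Extend it, non-equivariantly, to $A\otimes C(\Ga)$ by $\sigma'(a\otimes f)=f(1)\sigma^\infty(a)$. After adding a unital representation on $\ell^2\otimes I$, the underlying module is isomorphic to $I$. So (C3) provides an isometry $V:\cE^\infty\to I$, not invariant in general, such that $eV-V\sigma'(\dot e)$ is compact for all $e\in E'$.

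Let $\tilde p\in E'$ lift $1\otimes\delta_1$. Then $\tilde pV-V$ is compact, and hence so is $g(\tilde p)g(V)-g(V)$, where $g(V)=g\circ V\circ g^{-1}$. Since $g(\tilde p)^*h(\tilde p)\in I$ for $g\ne h$, the operators $g(V)^*h(V)$ are compact for $g\ne h$. Therefore
\[
W=|\Ga|^{-1/2}\sum_{g\in\Ga}g(V)
\]
is invariant and $W^*W-1$ is compact. As $\sigma$ is equivariant, $eW-W\sigma^\infty(\dot e)$ is compact for all $e\in E$.

Choose real isometries $s_0,s_1,\dots$ of $\ell^2$ with orthogonal ranges. Join $s_n$ to $s_{n+1}$ by $\cos(\frac\pi2r)s_n+\sin(\frac\pi2r)s_{n+1}$, $0\le r\le1$. This gives a norm-continuous path of invariant isometries $S_t$ of $\cE^\infty$. They commute with $\sigma^\infty$, and $\|kS_t\|\to0$ for every compact operator $k$. For large $t$, let $W_t$ be the isometry in the polar decomposition of $WS_t$. It is invariant, and $eW_t-W_t\sigma^\infty(\dot e)$ is compact and tends to $0$ for every $e\in E$. Finally, identify $\cE\oplus\cE^\infty$ with $\cE^\infty$ by the shift, and put
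\[
U_t(\xi\oplus\eta)=(1-W_tW_t^*)\xi+W_t(\eta\oplus W_t^*\xi).
\]
These are invariant unitaries satisfying~\eqref{eq:absorb}.
\end{proof}

\section{Lifts across the trace-kernel extension}\label{sec:lifts}

We need the stable uniqueness theorem in the present setting.

\begin{lem}\label{lem:stable}
Let $A$ be a separable unital $\Ga$-algebra. Let $(\vp,\psi)$ be a Cuntz pair of unital representations on a module $\cF$ over a separable $\Ga$-algebra, with $[\vp,\psi]=0$. Then there are a unital equivariant representation $\sigma$ on a module $\cE$, and invariant unitaries $v_n\in1+\cK(\cF\oplus\cE)$, such that $\Ad v_n\circ(\vp\oplus\sigma)\to\psi\oplus\sigma$ pointwise.
\end{lem}

\begin{proof}
By (K1) there are $\sigma$ and a norm-continuous path of invariant operators $F_t$ on $\cF\oplus\cE$ with the following properties. Modulo compacts, $F_t$ is unitary and commutes with $\pi=\vp\oplus\sigma$. Moreover $F_0=1$, and $F_1$ is a unitary with $\Ad F_1\circ\pi=\psi\oplus\sigma$.

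Let $D$ be the real $\cstar$-algebra of invariant operators commuting with $\pi(A)$ modulo $\cK=\cK(\cF\oplus\cE)$. Subdividing the path and lifting logarithms, we can write $F_1=ve^{h_1}\cdots e^{h_m}$. Here $v\in1+\cK$ is an invariant unitary and the $h_i\in D$ are skew-adjoint.

Let $(f_n)$ be an invariant approximate unit of $\cK$ which is quasicentral for $\pi(A)$. For $h\in D$, the derivations $[f_nhf_n,\cdot\,]$ of $\pi(A)+\cK$ are uniformly bounded and converge pointwise to $[h,\cdot\,]$. So their exponentials converge pointwise too. Take $v_n=v\,e^{f_nh_1f_n}\cdots e^{f_nh_mf_n}$.
\end{proof}

Let $B$, $A$ and $\theta$ be as in section~\ref{sec:abs}. A \emph{lift} of $\theta$ is a unital equivariant homomorphism $\vp:A\to B_\infty$ with $q\vp=\theta$. A \emph{formal lift} is a class $k\in\KK^\Ga(A,E_\theta)$ which maps to $1_A\in\KK^\Ga(A,A)$ and satisfies $k_*[1]=[1]$. If a formal lift exists, it splits the exact sequences of (K2), so that
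\begin{equation}\label{eq:inj}
\KK^\Ga(A,J)\to\KK^\Ga(A,E_\theta)\ \text{ and }\ \K_0^\Ga(J)\to\K_0^\Ga(E_\theta)\ \text{ are injective.}
\end{equation}

\begin{thm}\label{thm:lifts}
\begin{enumerate}
\item Two lifts $\vp,\psi$ of $\theta$ satisfy $\vp\sim\psi$ if and only if $[\vp,\psi]=0$ in $\KK^\Ga(A,J)$.
\item Every formal lift is the class of a lift.
\item If $\psi$ is a lift and $\lambda\in\KK^\Ga(A,J)$ satisfies $\lambda_*[1]=0$, then $\lambda=[\vp,\psi]$ for some lift $\vp$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Suppose $\psi=\Ad u\circ\vp$ with $u$ invariant. Then $q(u)$ commutes with $\theta(A)$. By Proposition~\ref{pro:tracial} there is a path of invariant unitaries $u_t\in B_\infty$ with $u_0=1$, $q(u_1)=q(u)$, and $q(u_t)$ commuting with $\theta(A)$. Thus $\Ad u_t\circ\vp$ is a homotopy of lifts. Its endpoint is conjugate to $\psi$ by an invariant unitary of $1+J$. Hence $[\vp,\psi]=0$.

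Conversely, suppose $[\vp,\psi]=0$. Choose an absorbing $E$ containing both images, so large that the class vanishes in $\KK^\Ga(A,I)$. Take $\sigma$ and $v_n$ from Lemma~\ref{lem:stable}, and take $U_t$ for this $\sigma$. Since~\eqref{eq:absorb} holds on all of $E$, the \emph{same} unitaries $U_t$ carry $\vp\oplus\sigma$ asymptotically to $\vp$ and $\psi\oplus\sigma$ asymptotically to $\psi$. So for large $n$ and $t$, the invariant unitary $U_tv_nU_t^*\in1+I$ conjugates $\vp$ to $\psi$ on a given finite set, with an error as small as we wish. A diagonal argument gives $\vp\sim\psi$.

\smallskip
(2) Choose an absorbing $E$ so large that the formal lift comes from a class $k\in\KK^\Ga(A,E)$ with the same two properties. Then~\eqref{eq:inj} also holds for $I\subset E$.

Let $(\rho,\sigma)$ satisfy~\eqref{eq:genlift}. In the matrix of $\rho(a)$, the upper left entry lies in $E$ and the off-diagonal entries are compact. So $\rho$ acts on the Hilbert $E$-module $E\oplus\cE$, where it forms a Cuntz pair with $0\oplus\sigma$. The class $\langle\rho,\sigma\rangle\in\KK^\Ga(A,E)$ of this pair maps to $1_A$. By (K3) such a pair $(\rho,\sigma)$ exists. By exactness, $k-\langle\rho,\sigma\rangle$ is the class of a Cuntz pair $(\pi_0,\pi_1)$ over $I$. Replacing $(\rho,\sigma)$ by $(\rho\oplus\pi_0,\sigma\oplus\pi_1)$, we arrange that $\langle\rho,\sigma\rangle=k$.

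Next we make $\rho$ and $\sigma$ unital. The projections $\rho(1)$ and $1\oplus\sigma(1)$ agree modulo compacts. The class of this pair in $\K_0^\Ga(I)$ maps to $k_*[1]-[1]=0$, so it vanishes. Apply Lemma~\ref{lem:stable} to the associated unital representations of $\CC\oplus\CC$. Close invariant projections that agree modulo compacts are conjugate by an invariant unitary in $1+\cK$. We therefore obtain an invariant projection $R$ on a module $\cE'$, and an invariant unitary $v\in1+\cK$, with
\[
v\bigl(\rho(1)\oplus R\bigr)v^*=1\oplus\sigma(1)\oplus R .
\]
Inducing a unital representation of $A$ from the trivial subgroup gives a unital equivariant representation on a separable Hilbert $\Ga$-space $\mathcal H$ containing an invariant unit vector. Enlarge $R\cE'$ to $R\cE'\otimes\mathcal H$, extending $R$ and $v$ by the identity. We may then assume that $R=\pi(1)$ for an equivariant representation $\pi$ of $A$. The pair $(\Ad v\circ(\rho\oplus\pi),\sigma\oplus\pi)$ still satisfies~\eqref{eq:genlift} and has class $k$. Compressing it to the range of $1\oplus\sigma(1)\oplus R$, we obtain a unital pair, which we again call $(\rho,\sigma)$.

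Take $U_t$ for $\sigma$ and put $\vp=\Ad U_0\circ\rho$. By~\eqref{eq:genlift} and~\eqref{eq:absorb}, $\vp(\dot e)-e\in I$ for all $e\in E$. So $\vp$ is a lift. The difference $k-[\vp]=\langle\rho,\sigma\rangle-\langle\vp\oplus\sigma,\sigma\rangle$ is the image of
\[
[\rho,\vp\oplus\sigma]=[\vp,\Ad U_0\circ(\vp\oplus\sigma)]\in\KK^\Ga(A,I).
\]
This class is zero, because $\Ad U_t\circ(\vp\oplus\sigma)$, $t\in[0,\infty]$, is a homotopy ending at $\vp$ through representations equal to $\vp$ modulo $I$.

\smallskip
(3) Apply (2) to $[\psi]+\lambda$ and use~\eqref{eq:inj}.
\end{proof}

\section{Realisation of equivariant $\KK$-classes}\label{sec:exist}

A map $r:\NN\to\NN$ with $r(n)\to\infty$ induces an equivariant endomorphism $r^*:(b_n)\mapsto(b_{r(n)})$ of $B_\infty$ and of $B^\infty$. It fixes $B$ pointwise.

\begin{lem}\label{lem:repar}
Let $A$ be separable and let $\vp:A\to B_\infty$ be unital and equivariant. If $r^*\vp\sim\vp$ for every $r$, then $\vp\sim\iota\vp'$ for a unital equivariant homomorphism $\vp':A\to B$.
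\end{lem}

\begin{proof}
Represent $\vp$ by maps $\vp_n:A\to B$. Fix a finite set $X\subset A$ and $\ve>0$. For all large $m$ and all $n\ge m$, some invariant unitary conjugates $\vp_n$ to within $\ve$ of $\vp_m$ on $X$. Indeed, otherwise the exceptional pairs would define a map $r$ with $r^*\vp\not\sim\vp$.

Let $X_k$ be increasing finite sets with dense union. Choose $m_1<m_2<\cdots$ and invariant unitaries $u_k$ with $\|u_k\vp_{m_{k+1}}(a)u_k^*-\vp_{m_k}(a)\|<2^{-k}$ for $a\in X_k$. The maps $\Ad(u_1\cdots u_{k-1})\circ\vp_{m_k}$ converge pointwise to a unital equivariant homomorphism $\vp'$. For $r(k)=m_k$ we have $\iota\vp'\sim r^*\vp\sim\vp$.
\end{proof}

\begin{thm}\label{thm:exist}
Let $B$ be admissible and $A$ a separable unital nuclear $\Ga$-algebra. Let $\vp_0:A\to B$ be a unital injective homomorphism, not assumed equivariant, such that $T(\vp_0)$ is equivariant. Let $\kappa\in\KK^\Ga(A,B)$ satisfy $\kappa_*[1]=[1]$, and suppose that $\kappa$ and $\vp_0$ have the same image in $\KK(A,B\otimes\cQ)$. Then there is a unital equivariant homomorphism $\vp:A\to B$ with
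\[
T(\vp)=T(\vp_0)\qquad\text{and}\qquad[\iota\vp]=\iota_*\kappa\ \text{ in }\KK^\Ga(A,B_\infty).
\]
\end{thm}

\begin{proof}
Put $M=B\otimes\cQ\otimes C(\Ga)$, and let $i:B\to M$ be the inclusion $b\mapsto b\otimes1\otimes1$. Define an equivariant unital homomorphism $\theta_0:A\to M$ by
\[
\theta_0(a)=\sum_{g\in\Ga}g\bigl(\vp_0(g^{-1}a)\bigr)\otimes1\otimes\delta_g .
\]
Sending a cycle to the family of its translates defines a map $\KK(A,B\otimes\cQ)\to\KK^\Ga(A,M)$. It takes $[\vp_0\otimes1]$ to $[\theta_0]$. It takes the image of $\kappa$ to $i_*\kappa$, since all translates of an equivariant cycle are canonically isomorphic to it. Hence $[\theta_0]=i_*\kappa$.

By Proposition~\ref{pro:tower}, the inclusion $B\subset B^\infty$ extends to an equivariant homomorphism $j:M\to B^\infty$ with
\begin{equation}\label{eq:j}
\tau\circ j=\tau|_B\otimes\tr\qquad(\tau\in T(B^\infty)).
\end{equation}
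In particular $j$ is injective. Put $\theta=j\theta_0$. As $T(\vp_0)$ is equivariant, $\tau\circ\theta=\tau|_B\circ\vp_0$ for all $\tau$. As $B$ is simple and $\vp_0$ is injective, $\theta$ is full.

\smallskip
We now construct a formal lift of $\theta$. Let $Y=q^{-1}(j(M))$, with quotient map $\pi:Y\to M$. Form the homotopy pull-backs
\begin{align*}
P&=\{(b,x,a)\in B\oplus C([0,1],M)\oplus A: x(0)=i(b),\ x(1)=\theta_0(a)\},\\
P'&=\{(y,x,a)\in Y\oplus C([0,1],M)\oplus A: x(0)=\pi(y),\ x(1)=\theta_0(a)\},
\end{align*}
and let $\Lambda:P\to P'$ be the map $(b,x,a)\mapsto(\iota b,x,a)$. Since $i_*\kappa=[\theta_0]$, the Mayer--Vietoris sequence of $P$ gives a class $k_0\in\KK^\Ga(A,P)$ with components $\kappa$ and $1_A$.

Embed $E_\theta$ in $P'$ by constant paths. This is a morphism of extensions of $A$, and on the ideals it is the inclusion of $J$ in the mapping cone of $\pi$. By (K2) it induces an isomorphism on $\KK^\Ga(A,-)$. Let $k\in\KK^\Ga(A,E_\theta)$ correspond to $\Lambda_*k_0$. It maps to $1_A$ in $\KK^\Ga(A,A)$ and to $\iota_*\kappa$ in $\KK^\Ga(A,B_\infty)$.

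Thus $k_*[1]-[1]$ vanishes in $\K_0^\Ga(B_\infty)\oplus\K_0^\Ga(A)$. The algebra $E_\theta$ is the pull-back of $B_\infty$ and $A$ over $B^\infty$, and $\K_1^\Ga(B^\infty)=0$. So $k_*[1]=[1]$ by Mayer--Vietoris. By Theorem~\ref{thm:lifts}, $k$ is the class of a lift $\psi:A\to B_\infty$ of $\theta$.

\smallskip
It remains to show that $r^*\psi\sim\psi$ for every $r$. By~\eqref{eq:j}, $r^*j$ and $j$ agree on traces. Proposition~\ref{pro:tracial} gives an invariant unitary $w\in B^\infty$ with $\Ad w\circ r^*j=j$. Both $j$ and $r^*j$ restrict to the inclusion of $B$, so $w$ commutes with $B$. By the same proposition there is a path of invariant unitaries $u_t\in B_\infty$ with $u_0=1$, $q(u_1)=w$, and $q(u_t)$ commuting with $B$.

The endomorphism $\Psi=\Ad u_1\circ r^*$ preserves $Y$ and satisfies $\pi\Psi=\pi$. So it acts on $P'$, through the first coordinate, and on $E_\theta\subset P'$. The maps
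\[
(b,x,a)\longmapsto(u_t\,\iota(b)\,u_t^*,\,x,\,a)
\]
form a homotopy from $\Lambda$ to $\Psi\Lambda$. Hence $\Psi_*k=k$, that is, the lifts $\Psi\psi$ and $\psi$ have the same class. By~\eqref{eq:inj} and Theorem~\ref{thm:lifts}, $r^*\psi\sim\Psi\psi\sim\psi$.

Lemma~\ref{lem:repar} now gives $\vp:A\to B$ with $\iota\vp\sim\psi$, and $\vp$ has the required properties.
\end{proof}

\section{$\KK^\Ga$-equivalence and conjugacy}\label{sec:conj}

Theorem~\ref{thm:exist} controls the class of $\vp$ only in $B_\infty$. The next lemma shows that this is enough.

\begin{lem}\label{lem:phantom}
Let $A$, $B$ and $D$ be admissible. Let $\vp:A\to B$ be equivariant, with $[\iota\vp]=\iota_*\kappa$. If $\psi,\psi':B\to D_\infty$ are equivariant and $q\psi=q\psi'$, then
\[
[\psi\vp,\psi'\vp]=\kappa^*[\psi,\psi']\quad\text{in }\KK^\Ga(A,J),
\]
where $J$ is the trace-kernel ideal of $D$.
\end{lem}

\begin{proof}
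The classes $[\vp]$ and $\kappa$ become equal in a separable $\Ga$-subalgebra $B_1$ with $B\subset B_1\subset B_\infty$. So it suffices to extend $\psi$ and $\psi'$ to equivariant homomorphisms on $B_1$ that agree modulo $J$.

Take a countable dense $\Ga$-stable $\mathbb Q[i]$-$^*$-subalgebra of $B_1$ which meets $B$ in a dense set. Represent each of its elements $b$ by a sequence $(b_k)$ with $\|b_k\|\le\|b\|$, constant if $b\in B$. For each $k$, the maps $b\mapsto\psi(b_k)$ and $b\mapsto\psi'(b_k)$ do not increase norms, agree modulo $J$, and coincide with $\psi$ and $\psi'$ on elements of $B$. As $k\to\infty$ they are asymptotically linear, multiplicative, $^*$-preserving and equivariant. A diagonal argument gives the desired extensions.
\end{proof}

\begin{thm}\label{thm:rigid}
Let $A$ and $B$ be admissible, and let $\kappa\in\KK^\Ga(A,B)$ be invertible with $\kappa_*[1]=[1]$. Let $\vp_0:A\to B$ be an isomorphism of the underlying complex $\cstar$-algebras such that $T(\vp_0)$ is equivariant. Suppose that $\kappa$ and $\vp_0$ have the same image in $\KK(A,B\otimes\cQ)$. Then there is an equivariant isomorphism $\Phi:A\to B$ with $T(\Phi)=T(\vp_0)$ and $[\iota\Phi]=\iota_*\kappa$.
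\end{thm}

\begin{proof}
The pair $(\vp_0^{-1},\kappa^{-1})$ satisfies the same hypotheses. Theorem~\ref{thm:exist} gives unital equivariant homomorphisms $\vp:A\to B$ and $\psi_0:B\to A$ with $T(\vp)=T(\vp_0)$, $T(\psi_0)=T(\vp_0)^{-1}$ and $[\iota\vp]=\iota_*\kappa$.

We first show that for admissible $D$ and unital equivariant $\psi,\psi':B\to D_\infty$,
\begin{equation}\label{eq:epi}
\psi\vp\sim\psi'\vp\quad\Longrightarrow\quad\psi\sim\psi'.
\end{equation}
Since $T(\vp)$ is injective, $q\psi$ and $q\psi'$ agree on traces. By Proposition~\ref{pro:tracial} we may conjugate $\psi'$ so that $q\psi=q\psi'$. Then $[\psi\vp,\psi'\vp]=0$ by Theorem~\ref{thm:lifts}(1). Since $\kappa$ is invertible, Lemma~\ref{lem:phantom} gives $[\psi,\psi']=0$. So $\psi\sim\psi'$, again by Theorem~\ref{thm:lifts}(1).

Next we construct a left inverse. The maps $q\iota\psi_0\vp$ and $q\iota$ from $A$ to $A^\infty$ agree on traces. So there is $\psi_1\sim\iota\psi_0$ with $q\psi_1\vp=q\iota$. The class $\lambda=[\iota,\psi_1\vp]$ annihilates $[1_A]$, and therefore $(\kappa^{-1})^*\lambda$ annihilates $[1_B]$. By Theorem~\ref{thm:lifts}(3) there is a lift $\psi:B\to A_\infty$ of $q\psi_1$ with $[\psi,\psi_1]=(\kappa^{-1})^*\lambda$. By Lemma~\ref{lem:phantom}, $[\psi\vp,\psi_1\vp]=\lambda$. Hence $[\psi\vp,\iota]=0$, and $\psi\vp\sim\iota$.

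For every $r$ we have $r^*\psi\vp\sim r^*\iota=\iota\sim\psi\vp$. So $r^*\psi\sim\psi$ by~\eqref{eq:epi}. Lemma~\ref{lem:repar} gives $\psi_2:B\to A$ with $\iota\psi_2\sim\psi$, and thus $\psi_2\vp\approx\id_A$. It follows that $(\iota\vp\psi_2)\vp\sim\iota\vp$. Applying~\eqref{eq:epi} with $D=B$, we get $\vp\psi_2\approx\id_B$.

Elliott's two-sided intertwining now yields an isomorphism $\Phi$ which is a pointwise limit of conjugates of $\vp$ by invariant unitaries. So $\Phi$ is equivariant and $\iota\Phi\sim\iota\vp$.
\end{proof}

The UCT has not been used so far. Say that $\kappa\in\KK^\Ga(A,B)$ and a map $\gamma$ from traces of $B$ to traces of $A$ are \emph{compatible} if $\gamma(\tau)(x)=\tau(\kappa_*x)$ for all $\tau$ and all $x$ in the complex group $\K_0(A)$.

\begin{thm}\label{thm:conj}
Let $A$ and $B$ be admissible $\Ga$-algebras whose underlying complex algebras satisfy the UCT. Then $A$ and $B$ are equivariantly isomorphic if and only if there are an invertible $\kappa\in\KK^\Ga(A,B)$ with $\kappa_*[1]=[1]$ and a compatible equivariant affine homeomorphism $\gamma:T(B)\to T(A)$. Every such pair is realised by an equivariant isomorphism $\Phi$, in the sense that $T(\Phi)=\gamma$ and $[\iota\Phi]=\iota_*\kappa$.
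\end{thm}

\begin{proof}
Necessity is clear. Given $(\kappa,\gamma)$, (C4) provides a complex isomorphism $\vp_0$ which induces $\gamma$, and induces $\kappa_*$ on complex $\K$-theory. The groups $\K_*(B\otimes\cQ)$ are divisible, so by the UCT a class in $\KK(A,B\otimes\cQ)$ is determined by its action on $\K$-theory. Theorem~\ref{thm:rigid} therefore applies.
\end{proof}

\begin{cor}\label{cor:morita}
Let $A$ and $B$ be as in Theorem~\ref{thm:conj}. They are equivariantly Morita equivalent if and only if there are an invertible $\kappa\in\KK^\Ga(A,B)$ and a compatible equivariant affine homeomorphism $\gamma:\RR_+T(B)\to\RR_+T(A)$ between the cones of positive traces.
\end{cor}

\begin{proof}
Only sufficiency needs proof. The image of $x=\kappa_*[1_A]$ in $\K_0(B)$ is $\Ga$-invariant, and it is strictly positive on traces. By (C2), for large $n$ it is the class of a projection $p_0\ne0,1$ in $M_n(B)$. Apply Theorem~\ref{thm:exist} to the embedding $\CC\oplus\CC\to M_n(B)$ given by $p_0$ and to the class $(x,n[1]-x)$. We obtain an invariant projection $p\in M_n(B)$ with $\iota_*[p]=\iota_*x$, and hence $[p]=x$.

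The corner $B'=pM_n(B)p$ is admissible, as one sees by compressing a central tower. It is equivariantly Morita equivalent to $B$. Under this equivalence $\kappa$ preserves units, and $\gamma$ maps $T(B')$ onto $T(A)$. So $A\cong B'$ by Theorem~\ref{thm:conj}.
\end{proof}

\begin{rem}
A trivially graded generalised action of $G$ on a unital algebra $A$, in the sense of~\cite{Mou}, is a saturated Fell bundle $(A_g)_{g\in G}$ with $A_1=A$. It is equivalent to the action of $G$ by automorphisms, given by translating indices, on the algebra of matrices $(a_{g,h})$ with $a_{g,h}\in A_{g^{-1}h}$. That algebra is unital and contains $A$ as a full corner. So Corollary~\ref{cor:morita} classifies, up to equivalence, the complex or ``real'' generalised actions on classifiable algebras with traces for which this action has the tracial Rokhlin property.
\end{rem}

\section{Classification of ``real'' $\cstar$-algebras and twisted groupoid algebras}\label{sec:real}

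From now on $G$ is trivial and $\Ga=\ZZ_2$, so that $\KK^\Ga=\KKR$. Every ``real'' structure on a classifiable algebra with a trace is then admissible.

The \emph{united $\K$-theory} $\KCRT(A)$ of a ``real'' algebra consists of the $\KR$-groups of $A\otimes C(X)$, together with the natural operations between them. Here $X$ is a point, a pair of points exchanged by the involution, or the circle with the antipodal involution~\cite{Bou,Boe}. These are the real, complex and self-conjugate $\K$-groups of the fixed-point algebra. We use two facts from~\cite{Bou,Boe}. A morphism between such invariants which is bijective on the complex part is an isomorphism. And if the complex algebras satisfy the UCT, every isomorphism $\KCRT(A)\to\KCRT(B)$ is induced by an invertible element of $\KKR(A,B)$.

\begin{thm}\label{thm:real}
Let $A$ and $B$ be ``real'' $\cstar$-algebras whose underlying complex algebras are classifiable. Let $\alpha:\KCRT(A)\to\KCRT(B)$ be an isomorphism with $\alpha[1_A]=[1_B]$ in $\KR_0(B)$. Let $\gamma:T(B)\to T(A)$ be an affine homeomorphism commuting with the involutions, such that
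\[
\gamma(\tau)(x)=\tau(\alpha x)\qquad(\tau\in T(B),\ x\in\K_0(A)).
\]
Then there is a ``real'' isomorphism $A\to B$ inducing $\alpha$ and $\gamma$.
\end{thm}

\begin{proof}
If there are no traces, both algebras are purely infinite and the result is in~\cite{BRS}. Otherwise, lift $\alpha$ to an invertible $\kappa\in\KKR(A,B)$ and apply Theorem~\ref{thm:conj}. The resulting isomorphism induces $\alpha$, because $\iota$ is injective on the $\KR$-groups of each $B\otimes C(X)$.
\end{proof}

\begin{cor}
The Jiang--Su algebra, and each UHF algebra of infinite type, has at most one ``real'' structure up to conjugacy. In particular, every real $\cstar$-algebra whose complexification is $M_{n^\infty}$ is isomorphic to $\bigotimes_{k\ge1}M_n(\RR)$.
\end{cor}

\begin{proof}
Let $A$ be one of these algebras, with any ``real'' structure. Then $\K_1(A)=0$, and $\K_0(A)$ is a subring $R$ of $\mathbb Q$ with $[1_A]=1$. If a prime is invertible in $R$, multiplication by it is bijective on the complex part of $\KCRT(A)$, hence on all of it. So the unit map $\CC\to A$ induces a morphism $\KCRT(\CC)\otimes R\to\KCRT(A)$. It is bijective on the complex part, so it is an isomorphism. The trace is unique. The invariant of Theorem~\ref{thm:real} therefore does not depend on the ``real'' structure.
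\end{proof}

We end with the consequence for twisted $\KR$-theory of groupoids. Let $\cG$ be a second-countable Hausdorff \'etale ``real'' groupoid with compact unit space. Let $\cL$ be a trivially graded ``real'' Fell line bundle over $\cG$. The united $\K$-theory of $\cstar_r(\cG;\cL)$ is made of the $\cL$-twisted $\KR$-groups of the ``real'' groupoids $\cG\times X$, for the three spaces $X$ above.

\begin{cor}
Consider the pairs $(\cG,\cL)$ for which $\cG$ is principal, minimal and amenable, and $\cstar_r(\cG;\cL)$ is $\cZ$-stable. The ``real'' algebra $\cstar_r(\cG;\cL)$ is determined up to isomorphism by:
\begin{enumerate}
\item these twisted $\KR$-groups, with their operations and the class of the unit;
\item the simplex of invariant probability measures on the unit space, with its involution and its pairing with twisted $\K^0$.
\end{enumerate}
\end{cor}

\begin{proof}
The complex algebra is unital, separable, simple and nuclear, and it satisfies the UCT~\cite{BL}. Since $\cG$ is principal, its traces are given by the invariant probability measures. Apply Theorem~\ref{thm:real}.
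\end{proof}

The hypotheses hold, for example, for the untwisted groupoid of a free minimal $\ZZ^d$-action on a finite-dimensional compact metric space~\cite{Sza1}, equipped with any involution.

\begin{thebibliography}{99}

\bibitem{BS} S. Baaj and G. Skandalis, \emph{$\cstar$-alg\`ebres de Hopf et th\'eorie de Kasparov \'equivariante}, $K$-Theory \textbf{2} (1989), 683--721.

\bibitem{BL} S. Barlak and X. Li, \emph{Cartan subalgebras and the UCT problem}, Adv. Math. \textbf{316} (2017), 748--769.

\bibitem{Boe} J. L. Boersema, \emph{Real $\cstar$-algebras, united $KK$-theory, and the universal coefficient theorem}, $K$-Theory \textbf{33} (2004), 107--149.

\bibitem{BRS} J. L. Boersema, E. Ruiz and P. J. Stacey, \emph{The classification of real purely infinite simple $\cstar$-algebras}, Doc. Math. \textbf{16} (2011), 619--655.

\bibitem{Bou} A. K. Bousfield, \emph{A classification of $K$-local spectra}, J. Pure Appl. Algebra \textbf{66} (1990), 121--163.

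\bibitem{CGSTW} J. R. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $^*$-homomorphisms I: unital simple nuclear $\cstar$-algebras}, arXiv:2307.06480.

\bibitem{CETW} J. Castillejos, S. Evington, A. Tikuisis and S. White, \emph{Classifying maps into uniform tracial sequence algebras}, M\"unster J. Math. \textbf{14} (2021), 265--281.

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple $\cstar$-algebras}, Invent. Math. \textbf{224} (2021), 245--290.

\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Asymptotic unitary equivalence in $KK$-theory}, $K$-Theory \textbf{23} (2001), 305--322.

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{On the classification of simple amenable $\cstar$-algebras with finite decomposition rank, II}, arXiv:1507.03437.

\bibitem{EK} G. A. Elliott and D. Kucerovsky, \emph{An abstract Voiculescu--Brown--Douglas--Fillmore absorption theorem}, Pacific J. Math. \textbf{198} (2001), 385--409.

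\bibitem{Gabe} J. Gabe, \emph{A new proof of Kirchberg's $\mathcal O_2$-stable classification}, J. Reine Angew. Math. \textbf{761} (2020), 247--289.

\bibitem{GS} J. Gabe and G. Szab\'o, \emph{The dynamical Kirchberg--Phillips theorem}, Acta Math. \textbf{232} (2024), 1--77.

\bibitem{Gio} T. Giordano, \emph{A classification of approximately finite real $\cstar$-algebras}, J. Reine Angew. Math. \textbf{385} (1988), 161--194.

\bibitem{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\cZ$-stable $\cstar$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{42} (2020), 63--450 and 451--539.

\bibitem{GH} K. R. Goodearl and D. E. Handelman, \emph{Classification of ring and $\cstar$-algebra direct limits of finite-dimensional semisimple real algebras}, Mem. Amer. Math. Soc. \textbf{69} (1987), no.~372.

\bibitem{HR} J. Hjelmborg and M. R\o rdam, \emph{On stability of $\cstar$-algebras}, J. Funct. Anal. \textbf{155} (1998), 153--170.

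\bibitem{Izu} M. Izumi, \emph{Finite group actions on $\cstar$-algebras with the Rohlin property, I}, Duke Math. J. \textbf{122} (2004), 233--280; \emph{II}, Adv. Math. \textbf{184} (2004), 119--160.

\bibitem{Kas} G. G. Kasparov, \emph{The operator $K$-functor and extensions of $\cstar$-algebras}, Math. USSR-Izv. \textbf{16} (1981), 513--572.

\bibitem{Kir} E. Kirchberg, \emph{Central sequences in $\cstar$-algebras and strongly purely infinite algebras}, Operator Algebras: The Abel Symposium 2004, Springer, 2006, 175--231.

\bibitem{LG} P.-Y. Le Gall, \emph{Th\'eorie de Kasparov \'equivariante et groupo\"\i des. I}, $K$-Theory \textbf{16} (1999), 361--390.

\bibitem{MS} H. Matui and Y. Sato, \emph{$\cZ$-stability of crossed products by strongly outer actions II}, Amer. J. Math. \textbf{136} (2014), 1441--1496.

\bibitem{Mou} E. M. Moutuou, \emph{Equivariant $KK$-theory for generalised actions and Thom isomorphism in groupoid twisted $K$-theory}, arXiv preprint, May 2013.

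\bibitem{Phi} N. C. Phillips, \emph{The tracial Rokhlin property for actions of finite groups on $\cstar$-algebras}, Amer. J. Math. \textbf{133} (2011), 581--636.

\bibitem{Ror} M. R\o rdam, \emph{The stable and the real rank of $\cZ$-absorbing $\cstar$-algebras}, Internat. J. Math. \textbf{15} (2004), 1065--1084.

\bibitem{Sch1} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. (2) \textbf{192} (2020), 309--352.

\bibitem{Sch2} C. Schafhauser, \emph{$KK$-rigidity of simple nuclear $\cstar$-algebras}, preprint, 2024.

\bibitem{Ska} G. Skandalis, \emph{Some remarks on Kasparov theory}, J. Funct. Anal. \textbf{56} (1984), 337--347.

\bibitem{Sta} P. J. Stacey, \emph{Real structure in direct limits of finite-dimensional $\cstar$-algebras}, J. London Math. Soc. (2) \textbf{35} (1987), 339--352.

\bibitem{Sto} E. St\o rmer, \emph{Real structure in the hyperfinite factor}, Duke Math. J. \textbf{47} (1980), 145--153.

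\bibitem{Sza1} G. Szab\'o, \emph{The Rokhlin dimension of topological $\ZZ^m$-actions}, Proc. Lond. Math. Soc. (3) \textbf{110} (2015), 673--694.

\bibitem{Sza2} G. Szab\'o, \emph{The uniqueness theorem for Kasparov theory}, preprint, 2026.

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $\cstar$-algebras}, Ann. of Math. (2) \textbf{185} (2017), 229--284.

\end{thebibliography}
\end{document}
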